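\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Obstacle problems for higher fractional powers]{Optimal regularity and free boundaries in obstacle problems for higher fractional powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity in the obstacle problem for $(-\Delta)^s$ in $\R^n$, for all $s>1$ and $n\geq1$. Solutions are $C^2$ for every smooth obstacle if and only if $n<2s-1$. In particular, solutions of the biharmonic obstacle problem need not be $C^2$ when $n\geq3$. For $1<s<2$ we prove that flat free boundaries are $C^{1,\alpha}$ near nondegenerate points, and that the nondegenerate part of the free boundary has dimension less than $n$. For $s>1$ close to $1$ we obtain the full analogue of Caffarelli's alternative between regular and singular points. As a consequence, equilibrium measures of Riesz kernels slightly less singular than the Coulomb kernel are absolutely continuous in every smooth external field. The proofs do not rely on a comparison principle.
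\end{abstract}

\maketitle

\section{Introduction}

The extension problems of Caffarelli--Silvestre \cite{CS} and Stinga--Torrea \cite{ST} turn nonlocal equations of order $2s<2$ into local ones. An early success of the technique was the obstacle problem for $(-\Delta)^s$, $0<s<1$. Caffarelli, Salsa and Silvestre \cite{CSS} proved that solutions are $C^{1+s}$ and that the free boundary is $C^{1,\alpha}$ near regular points, and singular points were studied next in \cite{GP}. Extension problems for $s>1$ were introduced in \cite{RS,Yang}, and Biswas and Stinga \cite{BS} identified the initial conditions that make them well posed. Their characterization turns the obstacle problem of any noninteger order into a local problem with a thin obstacle. It does not provide a maximum principle, however, and the two questions answered in \cite{CSS} have remained largely open for $s>1$: how regular is the solution, and how regular is the free boundary?

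In this paper we answer the first question for all $s>1$. We answer the second one at flat points for $1<s<2$, and at all nondegenerate points when $s$ is close to $1$.

Let $\Omega\subset\R^n$ be open and let $L^1_s=L^1(\R^n,(1+|x|)^{-n-2s}dx)$. Given an obstacle $\varphi\in C^\infty(\Omega)\cap L^1_s$, we say that $u\in H^s_{\loc}(\Omega)\cap L^1_s$ solves the obstacle problem in $\Omega$ if $u\geq\varphi$ in $\Omega$ and
\begin{equation}\label{eq:obstacle}
\langle(-\Delta)^su,\zeta\rangle\geq0
\end{equation}
for every $\zeta\in H^s(\R^n)$ with compact support in $\Omega$ such that $u+\zeta\geq\varphi$ in $\Omega$. Minimizers of the $\dot H^s$ energy above $\varphi$, with any exterior data, are solutions. The distribution $\mu=(-\Delta)^su$ is a nonnegative measure in $\Omega$, carried by the contact set $\Lambda=\{u=\varphi\}$. The free boundary $\partial\Lambda$ is the boundary of $\Lambda$ relative to $\Omega$.

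\begin{thm}[Optimal regularity for any $s>1$]\label{thm:optimal}
Let $s>1$ and $n\geq1$. Every solution $u$ of \eqref{eq:obstacle} is in $C^{1,1}_{\loc}(\Omega)$ and has a second order Taylor expansion at every point. Moreover, the following statements hold.
\begin{enumerate}[$(a)$]
\item If $n<2s-2$ then $u$ is locally in the H\"older--Zygmund class of order $2s-n$, and this order is optimal.
\item If $2s-2\leq n<2s-1$ then $u\in C^2(\Omega)$. Given any modulus of continuity $\omega$, there is a smooth obstacle for which the modulus of continuity of $D^2u$ near some point is not $O(\omega)$.
\item If $n\geq2s-1$ then there is a smooth obstacle for which $u\notin C^2(\Omega)$.
\end{enumerate}
\end{thm}

Thus the exponent $1+s$ of \cite{CSS} does not persist beyond $s=1$. We shall see that it does govern the solution near regular points. For $1<s<2$, we call a point $x_0\in\partial\Lambda$
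\begin{itemize}
\item \emph{regular} if, near $x_0$, the set $\Lambda$ is the subgraph in some direction of a function that is $C^{1,\alpha}$ for all $\alpha<s-1$, $u$ is $C^{1+s}$, and $(u-\varphi)/\dist(\cdot,\Lambda)^{1+s}$ extends to $\partial\Lambda$ as a positive continuous function;
\item \emph{singular} if $(u-\varphi)(x_0+x)=p(x)+o(|x|^2)$ for a quadratic form $p\neq0$;
\item \emph{degenerate} if $(u-\varphi)(x)|x-x_0|^{-n-2s}$ is integrable near $x_0$.
\end{itemize}
We say that $\Lambda$ is $\vep$-flat in $B_r(x_0)$ if, for some unit vector $e$,
$$\{(x-x_0)\cdot e\leq-\vep r\}\cap B_r(x_0)\subset\Lambda\cap B_r(x_0)\subset\{(x-x_0)\cdot e\leq\vep r\}.$$

\begin{thm}[The free boundary for $1<s<2$]\label{thm:flat}
Let $1<s<2$. There are $\delta,\vep>0$, depending only on $n$ and $s$, such that the following statements hold for every solution of \eqref{eq:obstacle}.
\begin{enumerate}[$(a)$]
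\item At a degenerate point, $\sup_{B_r(x_0)}(u-\varphi)=O(r^{2s})$. At a nondegenerate point, $\sup_{B_r(x_0)}(u-\varphi)\geq cr^{2s-\delta}$ for some $c>0$ and all small $r$. The nondegenerate points form a relatively open subset of $\partial\Lambda$ of Hausdorff dimension at most $n-\delta$.
\item If $u\geq\varphi$ in $\R^n$ and $(-\Delta)^s\varphi\geq0$ in $\Omega$ then there are no degenerate points.
\item If $x_0$ is nondegenerate and $\Lambda$ is $\vep$-flat in $B_r(x_0)$ for a sequence of radii $r\to0$ then $x_0$ is regular.
\end{enumerate}
\end{thm}

The sign condition in $(b)$ plays the role of the hypothesis $\Delta\varphi<0$ in the classical theory.

\begin{thm}[The free boundary for $s$ close to $1$]\label{thm:alternative}
For every $n\geq1$ there is $s_n>1$ such that the following statements hold for $1<s<s_n$ and every solution of \eqref{eq:obstacle}.
\begin{enumerate}[$(a)$]
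\item Every nondegenerate point is either regular or singular. The singular points are covered by countably many Lipschitz hypersurfaces.
\item The measure $\mu$ is absolutely continuous with respect to Lebesgue measure.
\end{enumerate}
\end{thm}

Under the sign condition, the whole free boundary is therefore a $C^{1,\alpha}$ hypersurface outside a closed, countably $(n-1)$-rectifiable set. Some restriction on $s$ is necessary. For $3/2<s<2$ the function $|x_n|^{2s-1}$ is a solution with zero obstacle, its free boundary points are nondegenerate but neither regular nor singular, and $\mu$ lives on a hyperplane. Our $s_n$ comes from a compactness argument and is not explicit. We do not know whether Theorem \ref{thm:alternative} holds for all $1<s\leq3/2$.

The $C^{1,1}$ bound in Theorem \ref{thm:optimal} is not new in the cases studied before. It is due to Frehse \cite{Frehse} for $s=2$, to Schild \cite{Schild} for polyharmonic problems with thin obstacles, and to Danielli, Haj Ali and Petrosyan \cite{DHP} for $1<s<2$. Caffarelli and Friedman \cite{CF} proved that solutions are $C^2$ when $s=n=2$. Our proofs of the $C^{1,1}$ and $C^2$ statements follow the potential theoretic method of \cite{CF}. Part $(c)$ shows that their planar theorem fails in every higher dimension, which as far as we know had not been decided.

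Aleksanyan \cite{Aleksanyan} proved a flatness theorem for $s=2$, assuming that the noncontact set is nontangentially accessible. We know of no earlier result like Theorem \ref{thm:flat} or Theorem \ref{thm:alternative} for noninteger $s>1$. See \cite{DHN} for recent progress on Bernoulli problems without a maximum principle.

The main difficulty is that comparison, barriers, the boundary Harnack inequality and the convexity of blow-ups, on which \cite{CSS} and \cite{CRS} rest, are all unavailable. We work directly in $\R^n$ and use three substitutes.
\begin{itemize}
\item For $1<s<2$ the kernel of $(-\Delta)^s$ is \emph{positive} off the diagonal. This destroys the maximum principle, but it also makes the tail of $u-\varphi$ act as a forcing term of the right sign. An energy argument, related to the one in \cite{Bernis}, then gives nondegeneracy and doubling.
\item The difference of two solutions satisfies a Caccioppoli inequality. This permits an improvement of flatness by linearization, with a Liouville theorem in the spirit of \cite{Grubb,ROS}.
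\item Where the contact set is thin, the Hessian of the far field obeys a differential inequality that keeps it from decaying to zero.
\end{itemize}
The idea of perturbing from $s=1$ is borrowed from the theory of nonlocal minimal surfaces \cite{CV}.

We mention one application. Let $n>2s$ and let $\mu$ minimize
$$\iint|x-y|^{2s-n}\,d\mu(x)\,d\mu(y)+2\int Q\,d\mu$$
among probability measures, where $Q$ is smooth and confining. The potential of $\mu$ solves \eqref{eq:obstacle} locally, with a constant minus $Q$ as obstacle. For such kernels, Balagu\'e, Carrillo, Laurent and Raoul \cite{BCLR} obtained the lower bound $n+2-2s$ for the dimension of minimizers of interaction energies. For $1<s<s_n$, Theorem \ref{thm:alternative}$(b)$ shows that our $\mu$ has a density, and so has full dimension $n$.

The paper is organized as follows. Section \ref{sec:prelim} contains a local representation formula. Theorem \ref{thm:optimal} is proved in Section \ref{sec:optimal}. Sections \ref{sec:energy} and \ref{sec:regular} treat nondegeneracy and regular points, and together prove Theorem \ref{thm:flat}. Section \ref{sec:alternative} contains the proof of Theorem \ref{thm:alternative}.

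\section{Solutions as potentials}\label{sec:prelim}

Throughout the paper,
$$P=(-\Delta)^s,\qquad\sigma=s-1,\qquad\beta=n-2\sigma,\qquad\|w\|_\kappa=\int_{\R^n}\frac{|w(x)|}{(1+|x|)^{n+\kappa}}\,dx.$$
If $w\in L^1_s$ vanishes near $x$ then
\begin{equation}\label{eq:kernel}
Pw(x)=\gamma\int_{\R^n}\frac{w(y)}{|x-y|^{n+2s}}\,dy,\qquad\gamma=\frac{4^s\Gamma(n/2+s)}{\pi^{n/2}\Gamma(-s)}.
\end{equation}
We have $\gamma>0$ for $1<s<2$, and $\gamma$ is comparable to $\sigma$ for $\sigma\leq1/4$.

We work with $v=u-\varphi$ and $g=P\varphi$. Accordingly, we say that $v\in H^s_{\loc}(\Omega)\cap L^1_s$ is a \emph{solution in $\Omega$ with forcing $g\in L^\infty_{\loc}(\Omega)$} if $v\geq0$ in $\Omega$ and $\langle Pv+g,\zeta\rangle\geq0$ whenever $\zeta\in H^s$ has compact support in $\Omega$ and $v+\zeta\geq0$ in $\Omega$. We write $\mu=Pv+g$ and $\Lambda=\{v=0\}\cap\Omega$. The function $v(rx)$ is a solution with forcing $r^{2s}g(rx)$.

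Let $\Phi$ be the fundamental solution of $P$, a multiple of $|x|^{2s-n}$ or of $|x|^{2s-n}\log|x|$. If $\beta<0$ then $\Phi\in C^2$. If $\beta\geq0$ then $-\Delta\Phi$ is the fundamental solution of $(-\Delta)^\sigma$. Hence, for some $c_0>0$, and after adding a multiple of $|x|^2$ to $\Phi$ when $\beta=0$,
\begin{equation}\label{eq:hessian}
-D^2\Phi(x)=c_0\begin{cases}k(x)\big(I-\beta\frac{x\otimes x}{|x|^2}\big),\quad k(x)=|x|^{-\beta},&\hbox{if}~\beta>0,\\[2pt]
k(x)I-\frac{x\otimes x}{|x|^2},\quad k(x)=\log\frac{16}{|x|},&\hbox{if}~\beta=0.\end{cases}
\end{equation}
For $|x|\leq2$ we have $|D^2\Phi|\leq Ck$ and $-\Delta\Phi\geq ck$. If $\beta<1$ then also $-D^2\Phi\geq ckI$. In addition, $k(x)\leq Ck(x')$ if $|x'|\leq3|x|$, and the averages of $k$ over small balls centered at $x$ are at most $Ck(x)$.

Fix $\chi\in C_c^\infty(B_{7/8})$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{3/4}$.

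\begin{lem}\label{lem:representation}
Let $v$ be a solution in $B_1$ with bounded forcing $g$, and let $\mu_1=\chi\mu$. Then
\begin{equation}\label{eq:mass}
\mu_1(\R^n)\leq C\big(\|v\|_{L^1(B_1)}+|\gamma|\,\|v\|_{2s}+\|g\|_\infty\big),
\end{equation}
with $C$ depending only on $n$ when $s<2$. In $B_{2/3}$,
\begin{equation}\label{eq:representation}
v=\Phi*\mu_1-\Phi*(\chi g)+h,\qquad\|h\|_{C^j(B_{2/3})}\leq C_j\|v\|_{2s}\quad\hbox{for all}~j.
\end{equation}
This representative of $v$ is the limit of its averages at every point, is nonnegative, and vanishes on $\supp\mu$.
\end{lem}

\begin{proof}
Testing $Pv+g=\mu$ with $\chi$ gives \eqref{eq:mass}. Testing it with $\chi(\Phi*\psi)$, $\psi\in C_c^\infty(B_{2/3})$, gives \eqref{eq:representation} with
\begin{equation}\label{eq:h}
h(x)=\int v(y)\,P\big[(1-\chi)\Phi(x-\cdot)\big](y)\,dy.
\end{equation}
The kernel here is smooth. For $|y|\geq1$ it equals $-\gamma\int\chi(y')\Phi(x-y')|y-y'|^{-n-2s}dy'$. This gives the bounds for $h$.

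The function $\Phi*(\chi g)$ is $C^{2,\alpha}$ for $\alpha<\min\{1,2\sigma\}$. The function $\Phi*\mu_1$ is lower semicontinuous. It is the limit of its averages, by dominated convergence where it is finite and by semicontinuity elsewhere. Hence $v\geq0$ everywhere and $\{v>0\}$ is open. In this open set, test functions of both signs are admissible, so $\mu=0$ there.
\end{proof}

Conversely, let $v\in H^s_{\loc}(\Omega)\cap L^1_s$ be continuous and nonnegative in $\Omega$. If $Pv+g$ is a nonnegative measure on whose support $v$ vanishes, then $v$ is a solution. This follows by mollifying the test functions.

\section{Optimal regularity}\label{sec:optimal}

\begin{prop}\label{prop:C11}
Let $v$ be a solution in $B_1$ and let $N=\|v\|_{2s}+\|g\|_\infty$. Then $\|v\|_{C^{1,1}(B_{1/2})}\leq CN$. If $\beta\geq0$ then $k*\mu_1\leq CN$ in $B_{1/2}$. At every $x\in B_{1/2}$, $v$ has a second order Taylor expansion with Hessian
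\begin{equation}\label{eq:H}
H(x)=\int D^2\Phi(x-y)\,d\mu_1(y)+H_0(x),\qquad H_0=D^2\big(h-\Phi*(\chi g)\big).
\end{equation}
Finally, if $\sigma\leq1/4$ then, with $C$ depending only on $n$,
\begin{equation}\label{eq:uniform}
\|\Delta v\|_{L^\infty(B_{1/2})}\leq C\big(\sigma\|v\|_{2s}+\|g\|_\infty\big).
\end{equation}
\end{prop}

\begin{proof}
If $\beta<0$, everything follows from Lemma \ref{lem:representation}. Let $\beta\geq0$ and $K=-\Delta\Phi$, so that $\Delta v=-K*\mu_1+\tr H_0$. We claim that $K*\mu_1\leq\tr H_0$ at every $x_0\in\supp\mu\cap\overline B_{5/8}$. Otherwise $\Delta v<0$ near $x_0$, by lower semicontinuity. The averages of $v$ over $B_r(x_0)$ would then be strictly smaller than $v(x_0)=0$, which is impossible.

Given $x\in B_{1/2}$, let $x_0$ be a nearest point of $\supp\mu\cap\overline B_{5/8}$, if this set is nonempty. Then $|x_0-y|\leq2|x-y|$ for every $y$ in this set, and the rest of $\mu_1$ is at distance at least $1/8$ from $x$. Therefore
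\begin{equation}\label{eq:nearest}
K*\mu_1(x)\leq C\sup_{B_{2/3}}|\tr H_0|+C\mu_1(\R^n)\sup_{1/8\leq|y|\leq2}K(y).
\end{equation}
It follows that $k*\mu_1\leq CN$ and $|D^2v|\leq CN$ in $B_{1/2}$.

In particular, $\mu$ has no atoms. By dominated convergence, $\fint_{B_r(x)}|D^2v-H(x)|\to0$ as $r\to0$, for every $x\in B_{1/2}$. The functions $r^{-2}(v(x+r\xi)-v(x)-r\nabla v(x)\cdot\xi)$ are bounded in $C^{1,1}$ and their Hessians converge in $L^1_{\loc}$ to $H(x)$. This gives the Taylor expansion.

If $\sigma\leq1/4$ then $K=2\sigma c_0|x|^{-\beta}$ with $c_0\leq C$, so $\|K\|_{L^1(B_2)}\leq C$. Applying $\Delta$ to \eqref{eq:h}, we get $|\tr H_0|\leq C(\sigma\|v\|_{2s}+\|g\|_\infty)$. Now \eqref{eq:uniform} follows from \eqref{eq:nearest} and \eqref{eq:mass}.
\end{proof}

At a point $x\in\Lambda$ we have $\nabla v(x)=0$ and $H(x)\geq0$. The point is singular precisely when $H(x)\neq0$.

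\begin{cor}\label{cor:strata}
For $0\leq j\leq n-1$, the set $\{x\in\Lambda:\dim\ker H(x)=j\}$ is covered by countably many Lipschitz graphs of dimension $j$. If $j\leq\beta$ then $\mu$ vanishes on every Lipschitz graph of dimension $j$.
\end{cor}

\begin{proof}
By the Taylor expansion, $\dist(y-x,\ker H(x))=o(|y-x|)$ as $y\to x$ within $\Lambda$. This cone condition implies the first statement \cite[Chapter~15]{Mattila}. We have seen that $\mu$ has no atoms if $\beta\geq0$. For $1\leq j\leq\beta$, a set of finite $\mathcal H^j$ measure carries no nonzero measure of finite $j$-energy \cite[Chapter~8]{Mattila}, whereas $k*\mu_1$ is bounded.
\end{proof}

\begin{prop}\label{prop:C2}
If $0\leq\beta<1$ then every solution is $C^2$.
\end{prop}

\begin{proof}
Let $x_j\to x_0\in B_{1/2}$ with $r_j=|x_j-x_0|>0$, and put $D_j=B_{r_j/2}(x_j)$. Outside $D_j$ we have $k(x_j-y)\leq Ck(x_0-y)$. By dominated convergence,
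\begin{equation}\label{eq:defect}
H(x_j)-H(x_0)=\int_{D_j}D^2\Phi(x_j-y)\,d\mu(y)+o(1).
\end{equation}
Thus it suffices to show that $d_j=\int_{D_j}k(x_j-y)\,d\mu(y)$ tends to $0$.

Suppose first that $x_j\in\supp\mu$. Along a subsequence, $(x_j-x_0)/r_j\to e$. Since $v(x_j)=0$, we have $H(x_0)e\cdot e=0$. As $-D^2\Phi\geq ckI$, \eqref{eq:defect} gives $0\leq H(x_j)e\cdot e\leq-cd_j+o(1)$. Hence $d_j\to0$.

In general we may assume that $D_j$ meets $\supp\mu$. Let $x_j'\in D_j$ be a point of $\supp\mu$ nearest to $x_j$. Then $d_j\leq C\int_{D_j}k(x_j'-y)\,d\mu(y)$. The part of this integral over $|y-x_j'|<|x_j'-x_0|/2$ tends to $0$ by the first case. The rest is at most $C\int_{B_{2r_j}(x_0)}k(x_0-y)\,d\mu(y)$, which also tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
The positive statements follow from Propositions \ref{prop:C11} and \ref{prop:C2} and, for $(a)$, from \eqref{eq:representation}, since $\Phi$ is locally in the H\"older--Zygmund class of order $2s-n$. If $n<2s-2$ then $u=\Phi$ solves \eqref{eq:obstacle} in $B_1$ with $\varphi=-M|x|^2$, for $M$ large. So $(a)$ is sharp.

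We construct the examples for $(b)$ and $(c)$ together. Write $x=(x',x_n)$. Let $q=0$ in case $(b)$. In case $(c)$, where $n\geq2$ and $\beta\geq1$, let $q=|x'|^2$. For $j\geq2$ put $p_j=2^{-j}e_n$ and $r_j=2^{-j-2}$. Choose $\chi_j\in C_c^\infty(B_{r_j}(p_j))$ with $0\leq\chi_j\leq1$ and $\chi_j=1$ on $B_{r_j/2}(p_j)$. These functions have disjoint supports. Fix $\delta_j>0$ such that $\|\delta_j|x-p_j|^2\chi_j\|_{C^j}\leq2^{-j}$, and fix radii $\rho_j<r_j/4$. In case $(b)$ we require that $j\omega(2\rho_j)<\delta_j/2$, and we may assume that $\omega(t)\geq t$.

For $\vep_j>0$ let
$$\varphi_j=\vep_j-q-\delta_j|x-p_j|^2.$$
Let $u_j$ minimize $\|w\|_{\dot H^s}$ among the $w\in H^s(\R^n)$ that are supported in $\overline B_3$ and satisfy $w\geq\varphi_j$ in $B_2$. Put $v_j=u_j-\varphi_j$ and $\mu_j=Pu_j|_{B_1}$. Comparison with $\vep_j$ times a fixed cutoff gives $\|u_j\|_{H^s}\leq C\vep_j$. By Proposition \ref{prop:C11}, $u_j\to0$ uniformly on $B_{3/2}$ as $\vep_j\to0$. Hence the contact set in $B_{3/2}$ shrinks to $p_j$, and $u_j\to0$ in $C^\infty_{\loc}(B_{3/2}\setminus\{p_j\})$. We can therefore take $\vep_j$ so small that:
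\begin{itemize}
\item $\supp\mu_j\subset B_{\rho_j/2}(p_j)$ and $\{\varphi_j\geq0\}\subset B_{\rho_j/2}(p_j)$;
\item the operator norm of $D^2u_j$ is less than $\delta_j/2$ on $\partial B_{\rho_j}(p_j)$;
\item $\|u_j\|_{H^s}+\|u_j\|_{L^\infty(B_1)}+\|(1-\chi_j)u_j\|_{C^j(B_1)}+\|\vep_j\chi_j\|_{C^j}\leq2^{-j}$.
\end{itemize}
Moreover, $\mu_j\neq0$. Indeed, $\chi_ju_j$ is a competitor, so $\|u_j\|_{\dot H^s}^2\leq\langle Pu_j,\chi_ju_j\rangle$. The right side vanishes if $\mu_j=0$, but $u_j(p_j)\geq\vep_j$.

Define $u=\sum_ju_j$ and, in $B_1$,
$$\varphi=-q+\sum_j\big[(1-\chi_j)u_j+\chi_j(\vep_j-\delta_j|x-p_j|^2)\big]\in C^\infty(\overline B_1).$$
Then
$$v=u-\varphi=\Big(1-\sum_j\chi_j\Big)q+\sum_j\chi_jv_j$$
is continuous and nonnegative, and it vanishes on the support of $Pu=\sum_j\mu_j$. Thus $u$ solves \eqref{eq:obstacle} in $B_1$.

In case $(c)$, suppose that $u$ is $C^2$ near $0$. Since $v=|x'|^2$ for $x_n<0$, we get $D^2_{x'}v(0)=2I$. By the implicit function theorem, $\{\nabla_{x'}v=0\}$ is a $C^1$ curve near $0$. This curve contains $\supp\mu_j$ for large $j$. Since $\beta\geq1$, Corollary \ref{cor:strata} gives $\mu_j=0$, a contradiction.

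In case $(b)$, suppose that the modulus of continuity of $D^2u$ near $0$ is $O(\omega)$. On $\partial B_{\rho_j}(p_j)$ we have $D^2v\geq\frac32\delta_jI$. So, for large $j$, $v$ is strictly convex in $B_{\rho_j}(p_j)$ and vanishes at no more than one point there. Then $\mu_j$ is an atom, which again contradicts Corollary \ref{cor:strata}.
\end{proof}

\section{Energy estimates and nondegeneracy}\label{sec:energy}

From now on $1<s<2$. In Lemmas \ref{lem:caccioppoli} and \ref{lem:deadcore} the constants depend only on $n$.

Let $\eta,\tilde\eta\in C_c^\infty(B_1)$ take values in $[0,1]$, with $\tilde\eta=1$ near $\supp\eta$. By \eqref{eq:kernel}, for $w\in H^s_{\loc}(B_1)\cap L^1_s$,
\begin{equation}\label{eq:identity}
\begin{aligned}
\langle Pw,\eta^2w\rangle&=\|\eta w\|_{\dot H^s}^2-\langle[P,\eta](\tilde\eta w),\eta w\rangle\\
&\quad+\gamma\iint\frac{(\eta^2w)(x)\,((1-\tilde\eta)w)(y)}{|x-y|^{n+2s}}\,dy\,dx.
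\end{aligned}
\end{equation}
For $f$ supported in $B_1$ we use the Poincar\'e inequality $\|f\|_{H^s}\leq C\|f\|_{\dot H^s}$ and
\begin{equation}\label{eq:commutator}
\|[P,\eta]f\|_{H^{-s}}\leq C\|\eta\|_{C^{n+5}}\|f\|_{H^{s-1}},\qquad\|f\|_{H^{s-1}}\leq C\|f\|_{H^s}^\theta\|f\|_{L^1}^{1-\theta},
\end{equation}
where $\theta=\frac{n+2}{n+4}$. The first inequality follows from
$$\big||\xi|^{2s}-|\xi'|^{2s}\big|\leq C\langle\xi-\xi'\rangle^4\langle\xi\rangle^s\langle\xi'\rangle^{s-1}.$$
The second is Nash's inequality, obtained by separating low and high frequencies.

\begin{lem}\label{lem:caccioppoli}
Let $w\in H^s_{\loc}(B_1)\cap L^1_s$, let $f$ be bounded and let $\nu$ be a nonnegative measure. Suppose that $\langle Pw,\eta^2w\rangle+\int\eta^2d\nu\leq\int f\eta^2w$ for all $\eta\in C_c^\infty(B_1)$. Then
$$\|w\|_{H^s(B_{1/2})}^2+\nu(B_{1/2})\leq C\big(\|w\|_{2s}+\|f\|_\infty\big)^2.$$
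\end{lem}

\begin{proof}
Let $N=\|w\|_{2s}+\|f\|_\infty$. Take cutoffs $\eta_i$, $i\geq0$, adapted to balls whose radii increase geometrically from $1/2$ to $3/4$, with $\eta_{i+1}=1$ near $\supp\eta_i$. By \eqref{eq:identity} and \eqref{eq:commutator},
$$\|\eta_iw\|_{H^s}^2+\int\eta_i^2\,d\nu\leq C^{i+1}\big(\|\eta_{i+1}w\|_{H^{s-1}}^2+N^2\big).$$
So $a_i=\|\eta_iw\|_{H^s}+N$ satisfies $a_i\leq C^{i+1}a_{i+1}^\theta N^{1-\theta}$. Since $a_i$ grows at most geometrically and $\theta<1$, iteration gives $a_0+a_1\leq CN$. The lemma follows.
\end{proof}

If $v_1$ and $v_2$ are solutions, with measures $\mu_{v_i}$ and forcings $g_i$, then $v_i\mu_{v_i}=0$. Hence Lemma \ref{lem:caccioppoli} applies with
\begin{equation}\label{eq:difference}
w=v_1-v_2,\qquad\nu=v_1\mu_{v_2}+v_2\mu_{v_1},\qquad f=g_2-g_1.
\end{equation}

For $v\geq0$ in $\R^n$ define the mass and the tail
$$m(r)=\int_{B_r}v\,dx,\qquad T(r)=\gamma\int_{|y|>r}\frac{v(y)}{|y|^{n+2s}}\,dy.$$
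The next lemma replaces the barrier argument of the second order theory.

\begin{lem}\label{lem:deadcore}
There is $\vep_1>0$ with the following property. Let $v\geq0$ in $\R^n$ be a solution in $B_r$. If $g\geq-\vep_1T(r)$ in $B_r$ and $m(r)\leq\vep_1r^{n+2s}T(r)$ then $v=0$ in $B_{r/4}$.
\end{lem}

\begin{proof}
We may assume that $r=1$ and $T(1)=1$. We have
$$\langle Pv,\eta^2v\rangle=-\int g\eta^2v\leq\vep_1\int\eta^2v.$$
Since $\gamma>0$ and $v\geq0$, the last term in \eqref{eq:identity} is at least $2^{-n-4}\int\eta^2v$. Thus, for $\vep_1\leq2^{-n-5}$,
\begin{equation}\label{eq:degiorgi}
\|\eta v\|_{H^s}^2+\int\eta^2v\leq C\|\eta\|_{C^{n+5}}^2\|\tilde\eta v\|_{H^{s-1}}^2.
\end{equation}
The iteration in the previous proof, now with $N=m(1)$, gives $\|v\|_{H^s(B_{1/2})}\leq C\vep_1$.

Next take cutoffs $\eta_i$ adapted to balls whose radii decrease geometrically from $1/2$ to $1/4$, with $\eta_i=1$ near $\supp\eta_{i+1}$. Let $Y_i=\|\eta_iv\|_{H^s}^2+\int\eta_i^2v$. Then $Y_0\leq C\vep_1$, $\|\eta_iv\|_{H^s}^2\leq C^iY_{i-1}$ and $\|\eta_iv\|_{L^1}\leq Y_{i-1}$. By \eqref{eq:degiorgi} and \eqref{eq:commutator}, $Y_{i+1}\leq C^iY_{i-1}^{2-\theta}$. As $2-\theta>1$, we get $Y_{2i}\to0$ if $\vep_1$ is small.
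\end{proof}

Suppose that $v\geq0$ in $\R^n$ is a solution in $B_{r_1}$, that $0\in\partial\Lambda$ and that $g\geq-\vep_1T(r_1)$. Since $T$ is nonincreasing, Lemma \ref{lem:deadcore} gives
\begin{equation}\label{eq:nondeg}
m(r)\geq\vep_1r^{n+2s}T(r)\qquad\hbox{for}~0<r\leq r_1.
\end{equation}
Consider
$$\Theta(r)=\frac{m(r)}{r^{n+2s}}+\frac{T(r)}{\gamma}=(n+2s)\int_r^\infty\frac{m(\rho)}{\rho^{n+2s}}\,\frac{d\rho}{\rho}.$$
By \eqref{eq:nondeg}, $\Theta(r)$ is comparable to $r^{-n-2s}m(r)$. Hence $-r\Theta'(r)\geq\delta\Theta(r)$ for some $\delta=\delta(n,s)\in(0,\sigma)$. Integrating, we obtain the doubling inequality
\begin{equation}\label{eq:doubling}
\fint_{B_R}v\leq C\Big(\frac Rr\Big)^{2s-\delta}\fint_{B_r}v\qquad\hbox{for}~0<r\leq R\leq r_1,
\end{equation}
with $C=C(n,s)$. In particular, $\fint_{B_r}v\geq cr^{2s-\delta}$, and so $0$ is nondegenerate.

\begin{proof}[Proof of Theorem \ref{thm:flat}$(a)$ and $(b)$]
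Under the hypotheses of $(b)$ we have $v\geq0$ in $\R^n$ and $g\geq0$. So the argument above applies at every free boundary point.

For $(a)$, we translate, rescale, and multiply $v$ by a cutoff, which changes $g$ by a smooth function. We may then assume, here and below, that
\begin{equation}\label{eq:normalization}
\begin{gathered}
v\geq0~\hbox{is bounded, has compact support, and is a solution in}~B_1,\\
g~\hbox{is smooth and bounded, and}~x_0=0.
\end{gathered}
\end{equation}
If $0$ is degenerate then $\|v(r\,\cdot)\|_{2s}\leq Cr^{2s}$. Proposition \ref{prop:C11} and \eqref{eq:mass} then give
\begin{equation}\label{eq:degenerate}
\sup_{B_r}v\leq Cr^{2s},\qquad\mu(B_r)\leq Cr^n.
\end{equation}

If $0$ is nondegenerate then $T(r)\to\infty$ as $r\to0$. Choose $r_1$ with $\vep_1T(r_1)>\|g\|_\infty$. This inequality persists when the center is moved slightly. So \eqref{eq:nondeg} and \eqref{eq:doubling} hold at all free boundary points near $0$, and all of them are nondegenerate.

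At such a point $x$, consider $v(x+r\,\cdot)/\fint_{B_r(x)}v$ for $r<r_1/4$. By \eqref{eq:nondeg}, its $L^1_s$ norm and its forcing are bounded by $C(n,s)$. Hence so is its Lipschitz norm in $B_1$. Since its average over $B_1$ is $1$, the ball $B_r(x)$ contains a ball of radius $c(n,s)r$ in which $v>0$. Thus $\partial\Lambda$ is porous near $0$. After decreasing $\delta$, its dimension there is at most $n-\delta$.
\end{proof}

Assume \eqref{eq:normalization} with $0$ nondegenerate. Let
$$v_r(x)=\frac{v(rx)}{\fint_{B_r}v},$$
and let $g_r$ and $\mu_r$ be its forcing and measure. Fix $\kappa\in(2s-\delta,2s)$. By \eqref{eq:doubling} and the boundedness of $v$, as $r\to0$,
\begin{equation}\label{eq:tight}
\|g_r\|_\infty\to0,\qquad\int_{|x|>R}\frac{v_r(x)}{|x|^{n+\kappa}}\,dx\leq C(n,s,\kappa)R^{2s-\delta-\kappa}+o(1),
\end{equation}
uniformly in $R\geq1$. By Proposition \ref{prop:C11}, every sequence $r\to0$ has a subsequence along which $v_r$ converges in $C^1_{\loc}$ and in the norm $\|\cdot\|_\kappa$. We call the limit $V$ a \emph{blow-up}. It is a $C^{1,1}_{\loc}$ solution in $\R^n$ with zero forcing and $\fint_{B_1}V=1$. By \eqref{eq:doubling}, $0$ is a free boundary point of $V$.

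\section{Regular points}\label{sec:regular}

For $c>0$, $|e|=1$ and $t\in\R$, let
$$U_{c,e,t}(x)=c(x\cdot e-t)_+^{1+s}.$$
In one variable, the Fourier transform and homogeneity give
$$P\tau_+^{1+s}=\frac{\Gamma(2+s)}{\Gamma(2-s)}\,\tau_-^{1-s}.$$
The right side is nonnegative and locally integrable, because $s<2$. So $U_{c,e,t}$ is a solution in $\R^n$ with zero forcing. Differentiating in the parameters, we see that every function $(x_n)_+^s(a+b\cdot x)$ is annihilated by $P$ in $\{x_n>0\}$.

\begin{lem}[Liouville theorem]\label{lem:liouville}
Let $1+s<\kappa<2s$ and let $w\in H^s_{\loc}(\R^n)$ satisfy $\|w\|_\kappa<\infty$. If $w=0$ in $\{x_n<0\}$ and $Pw=0$ in $\{x_n>0\}$ then $w=(x_n)_+^s(a+b\cdot x)$ for some $a\in\R$ and $b\in\R^n$.
\end{lem}

\begin{proof}
Suppose first that $w$ depends only on $\tau=x_n$. The Fourier transforms of $w$ and $Pw$ are boundary values of functions $W$ and $F$ of tempered growth, holomorphic in the lower and in the upper half-plane, respectively. For real $\xi\neq0$ we have $F=|\xi|^{2s}W$, that is, $(i\xi)^sW=(-i\xi)^{-s}F$. The two sides therefore define a single holomorphic function in $\C\setminus\{0\}$. It is bounded by $C(|\xi|+|\xi|^{-1})^\ell|\operatorname{Im}\xi|^{-\ell}$ for some $\ell\geq1$. The mean value inequality for its modulus to the power $1/(2\ell)$, on discs of radius $|\xi|/2$, gives polynomial bounds at $0$ and at $\infty$. So it is a Laurent polynomial, and $w$ is a finite sum of multiples of the distributions $\tau_+^{s+j}$, $j\in\mathbb Z$. The condition $w\in H^s_{\loc}$ forces $j\geq0$, and the growth condition forces $j\leq1$.

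In general, $\eta^2w$ is a limit in $H^s$ of test functions supported in $\{x_n>0\}$. Hence $\langle Pw,\eta^2w\rangle=0$ and Lemma \ref{lem:caccioppoli} applies at all scales. If $\int_{B_R}|w|\leq CR^\ell$ for $R\geq1$, with $0\leq\ell<n+2s$, it gives $\int_{B_R}|\nabla w|\leq CR^{\ell-1}$. Thus a tangential difference $w(\cdot+h)-w$, $h_n=0$, satisfies the same hypotheses as $w$, with growth lowered by one power. After finitely many steps all such differences vanish. So $w$ is a polynomial in $x'$, say of degree $d$.

The coefficients of degree $d$ are differences of order $d$ of $w$, so the first case applies to them. As $\kappa-2<s$, we must have $d\leq1$. If $d=1$, these coefficients are multiples of $(x_n)_+^s$, since $\kappa-1<1+s$. Subtracting the corresponding terms $b_ix_i(x_n)_+^s$ reduces us to the first case.
\end{proof}

Fix $0<\alpha<s-1$ and $1+s+\alpha<\kappa<2s$. We write $w^\rho(x)=\rho^{-1-s}w(\rho x)$, so that $(U_{c,e,t})^\rho=U_{c,e,t/\rho}$.

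\begin{lem}[Improvement of flatness]\label{lem:improvement}
There are $\rho\in(0,1/2)$ and $\vep_0,C_0>0$ with the following property. Let $v\geq0$ in $\R^n$ be a solution in $B_{1/\vep_0}$ with $0\in\partial\Lambda$. Suppose that, for some $0<\vep\leq\vep_0$, $c\in[1/2,2]$, $|e|=1$ and $|t|\leq1$,
$$\|v-U_{c,e,t}\|_\kappa\leq\vep,\qquad\|g\|_\infty\leq\vep_0\vep.$$
Then there are parameters $(c',e',t')$, within distance $C_0\vep$ of $(c,e,t)$, such that $|t'|\leq\rho$ and
$$\|v^\rho-U_{c',e',t'/\rho}\|_\kappa\leq\rho^\alpha\vep.$$
\end{lem}

\begin{proof}
Choose $\rho$ such that $2^{n+\kappa+2}\rho^{\kappa-1-s}\leq\rho^\alpha$. The constant $C_0$ is specified below. If no $\vep_0$ works, there are counterexamples $v_j$, $U_j$, $\vep_j$ for a sequence $\vep_0\to0$. We may assume that $e=e_n$ for all $j$, and that $c_j\to c$ and $t_j\to t$. Then $v_j\to U_{c,e_n,t}$ in $\|\cdot\|_\kappa$, and also in $C^1_{\loc}$ by Proposition \ref{prop:C11}.

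Since $v_j(0)=0$, we have $t\geq0$. If $t>0$, the mass of $v_j$ in $B_t$ tends to $0$ while its tail has a positive limit. Lemma \ref{lem:deadcore} then gives $v_j=0$ near $0$, which is excluded. Hence $t=0$.

Let $w_j=(v_j-U_j)/\vep_j$. By Lemma \ref{lem:caccioppoli} and \eqref{eq:difference}, the $w_j$ are bounded in $H^s_{\loc}$ and
\begin{equation}\label{eq:penalty}
\int_{B_R}v_j\,d\mu_{U_j}\leq C_R\,\vep_j^2\qquad\hbox{for every}~R.
\end{equation}
A subsequence converges in $L^1_{\loc}$ to some $w\in H^s_{\loc}$ with $\|w\|_\kappa\leq1$. It also converges in $L^1_s$, because $\kappa<2s$.

On a compact subset of $\{x_n<0\}$ and for large $j$, we have $w_j=v_j/\vep_j\geq0$, and the density of $\mu_{U_j}$ is bounded below. So \eqref{eq:penalty} gives $w=0$ in $\{x_n<0\}$. On a compact subset of $\{x_n>0\}$, both $v_j$ and $U_j$ are eventually positive, so $Pw_j=-g_j/\vep_j\to0$. By Lemma \ref{lem:liouville}, $w=(x_n)_+^s(a+b\cdot x)$, and $|a|+|b|\leq C$ since $\|w\|_\kappa\leq1$.

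The map $(c,e,t)\mapsto U_{c,e,t}$ is $C^1$ with respect to $\|\cdot\|_\kappa$. The range of its differential at $(c,e_n,0)$ consists exactly of the functions of this form. Hence there are $U_j'$, with parameters within $C_0\vep_j$ of those of $U_j$, such that $(U_j'-U_j)/\vep_j\to w$ in $\|\cdot\|_\kappa$. Here $C_0$ depends only on $n$, $s$ and $\kappa$. For large $j$ we have $|t_j'|\leq\rho$, $\|v_j-U_j'\|_\kappa\leq3\vep_j$ and $\|v_j-U_j'\|_{L^1(B_1)}=o(\vep_j)$. Therefore
$$\|(v_j-U_j')^\rho\|_\kappa=\rho^{\kappa-1-s}\int\frac{|v_j-U_j'|}{(\rho+|x|)^{n+\kappa}}\,dx\leq\rho^{\kappa-1-s}\big(3\cdot2^{n+\kappa}+o(1)\big)\vep_j\leq\rho^\alpha\vep_j.$$
This is a contradiction.
\end{proof}

\begin{prop}\label{prop:regular}
There is $\vep_2>0$ with the following property. Let $v\geq0$ in $\R^n$ be a bounded solution in $B_{1/\vep_2}$ with $0\in\partial\Lambda$. If $\|g\|_\infty\leq\vep_2$ and $\|v-U_{1,e,0}\|_\kappa\leq\vep_2$ for some $e$, then $0$ is regular.
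\end{prop}

\begin{proof}
Fix $\vep\leq\vep_0$ with $C_0\vep/(1-\rho^\alpha)\leq1/2$. If $\vep_2$ is small, the hypotheses of Lemma \ref{lem:improvement} hold for $v(x+\cdot)$ at every $x\in\partial\Lambda$ near $0$. The forcing of $v^\rho$ is $\rho^{s-1}g(\rho\,\cdot)$ and $\alpha<s-1$, so the lemma can be iterated.

We get parameters $(c_i,e_i,t_i)$ that approximate $v(x+\cdot)^{\rho^i}$ with error $\rho^{i\alpha}\vep$. They satisfy $|t_i|\leq1$ and
$$|c_{i+1}-c_i|+|e_{i+1}-e_i|+|\rho t_{i+1}-t_i|\leq C\rho^{i\alpha}.$$
Hence $c_i\to c(x)\in[1/2,2]$ and $e_i\to e(x)$. Also $|t_i|\leq C\rho^{i\alpha}$, because $t_i=\sum_{l\geq i}\rho^{l-i}(t_l-\rho t_{l+1})$. It follows that
\begin{equation}\label{eq:expansion}
\|v(x+\cdot)^r-U_{c(x),e(x),0}\|_\kappa\leq Cr^\alpha\qquad\hbox{for}~0<r\leq1.
\end{equation}
By Proposition \ref{prop:C11}, the convergence as $r\to0$ also holds in $C^1_{\loc}$, uniformly in $x$.

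On the compact set where $c\in[1/2,2]$ and $|t|\leq1$, the map $(c,e,t)\mapsto U_{c,e,t}\in L^1(B_4)$ is an injective immersion, and hence bi-Lipschitz. Comparing \eqref{eq:expansion} at two free boundary points $x$ and $y$, with $r=|x-y|$, we obtain
\begin{equation}\label{eq:normals}
|c(x)-c(y)|+|e(x)-e(y)|\leq Cr^\alpha,\qquad|(x-y)\cdot e(y)|\leq Cr^{1+\alpha}.
\end{equation}
Take a small cylinder centered at $0$, with axis $e(0)$ and height equal to its diameter. By \eqref{eq:normals}, each segment parallel to the axis meets $\partial\Lambda$ at most once. By \eqref{eq:expansion}, $v>0$ on the top of the cylinder. By \eqref{eq:expansion} and Lemma \ref{lem:deadcore}, $v=0$ near its bottom. So $\Lambda$ is a subgraph in the cylinder, and \eqref{eq:normals} shows that the graph is $C^{1,\alpha}$.

Let $d=\dist(\cdot,\Lambda)$. Using \eqref{eq:expansion} at a nearest free boundary point, we see that $v/d^{1+s}$ extends continuously to $\partial\Lambda$ with value $c(x)$. Since $s-1<2\sigma$, \eqref{eq:representation} gives $|D^2v|\leq Cd^{s-1}$ and $[D^2v]_{C^{s-1}}\leq C$ on each ball $B_{d(z)/2}(z)$ near $0$. Thus $v\in C^{1+s}$ near $0$.

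Finally, $v\leq C|x|^{1+s}$ in $\R^n$. So $v^r\to U_{c(0),e(0),0}$ in $\|\cdot\|_{\kappa'}$ for every $\kappa'>1+s$, and the argument can be repeated with any $\alpha<s-1$.
\end{proof}

From now on we take $\alpha=\sigma/2$ and fix $\kappa$ with $\max\{1+s+\alpha,2s-\delta\}<\kappa<2s$. By Proposition \ref{prop:regular}, a nondegenerate point is regular as soon as one of its blow-ups has the form $U_{c,e,0}$. We also note that
\begin{equation}\label{eq:halfspace}
\begin{gathered}
\hbox{if}~V\in C^{1,1}_{\loc}~\hbox{is nonzero and nonnegative, and satisfies the}\\
\hbox{hypotheses of Lemma \ref{lem:liouville}, then}~V=U_{c,e_n,0}~\hbox{for some}~c>0.
\end{gathered}
\end{equation}
Indeed, as $s<2$, the factor $a+b\cdot x$ must vanish on $\{x_n=0\}$.

\begin{proof}[Proof of Theorem \ref{thm:flat}$(c)$]
If no $\vep$ works, there are solutions $v_j$ as in \eqref{eq:normalization} for which $0$ is nondegenerate and not regular, while the contact set is $j^{-2}$-flat in arbitrarily small balls $B_{r}$. Choose such a radius $r_j$ so small that, for $V_j=(v_j)_{r_j/j}$, the forcing and the term $o(1)$ in \eqref{eq:tight} are at most $1/j$. After rotations, $V_j=0$ in $B_j\cap\{x_n\leq-1/j\}$ and $V_j>0$ in $B_j\cap\{x_n>1/j\}$.

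By \eqref{eq:tight} and Proposition \ref{prop:C11}, a subsequence converges in $\|\cdot\|_\kappa$ to a function $V$ as in \eqref{eq:halfspace}. So Proposition \ref{prop:regular} applies to a multiple of $V_j$ for large $j$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:alternative}}\label{sec:alternative}

In this section $\sigma$ is small and, unless stated otherwise, constants depend only on $n$. We write $\vartheta(r)=|\Lambda\cap B_r|/|B_r|$.

\subsection{The limit as $s\to1$}

Let $v\geq0$ in $\R^n$ be a solution in $B_{2R}$ with $0\in\partial\Lambda$ and $|g|\leq\vep_1T(2R)$. Rescaling \eqref{eq:uniform}, we get
$$\sup_{B_R}|\Delta v|\leq C\sigma R^{-2}\fint_{B_R}v+CR^{2\sigma}T(R).$$
Since $v(0)=0$, we also have $\fint_{B_R}v\leq CR^2\sup_{B_R}|\Delta v|$. For small $\sigma$ the first term above can therefore be absorbed. Together with \eqref{eq:nondeg} and \eqref{eq:mass}, this gives
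\begin{equation}\label{eq:twosided}
\begin{gathered}
C^{-1}R^{2s}T(R)\leq\fint_{B_R}v\leq CR^{2s}T(R),\\
\sup_{B_R}|\Delta v|\leq CR^{2\sigma}T(R),\qquad\mu(B_{R/2})\leq CR^nT(R).
\end{gathered}
\end{equation}

Let $\mathcal G_s$ be the class of $v\geq0$ that are solutions in $B_{1/\sigma}$ with $0\in\partial\Lambda$, $\fint_{B_1}v=1$ and $|g|\leq\sigma T(1/\sigma)$. At a nondegenerate point, $v_r\in\mathcal G_s$ for all small $r$. If $V$ is a blow-up then $V_r\in\mathcal G_s$ for all $r>0$.

\begin{lem}\label{lem:limit}
Let $s_j\to1$ and $v_j\in\mathcal G_{s_j}$. A subsequence converges in $C^1_{\loc}$ to a function $v\geq0$ of quadratic growth such that $0\in\partial\{v>0\}$ and
$$\Delta v=c\,\mathbf 1_{\{v>0\}}\quad\hbox{in}~\R^n,\qquad\hbox{for some}~c>0.$$
Moreover, $\mu_{v_j}\rightharpoonup c-\Delta v$, and $v_j$ vanishes on any given compact subset of the interior of $\{v=0\}$ when $j$ is large.
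\end{lem}

\begin{proof}
By \eqref{eq:twosided}, $T_j(1)$ is comparable to $1$ and the $v_j$ are precompact in $C^1_{\loc}$. Assume that $v_j\to v$ and $T_j(1)\to c>0$. Since $\gamma_j\to0$, the tail of $v_j$ outside any fixed ball, with any center, also tends to $c$. By \eqref{eq:twosided}, $\fint_{B_R}v$ is comparable to $R^2$ for all $R>0$, and $\Delta v$ is bounded.

Let $\zeta$ be a test function and split $\int v_j(-\Delta)^{s_j}\zeta$ at $|y|=R$, with $R$ large. The inner part tends to $-\int v\Delta\zeta$. By \eqref{eq:kernel}, the outer part is $T_j(R)(\int\zeta+O(1/R))$. As $g_j\to0$, we conclude that $\mu_{v_j}\rightharpoonup c-\Delta v$. This measure vanishes where $v>0$, and $\Delta v=0$ almost everywhere on $\{v=0\}$. This proves the equation. The last assertion follows from Lemma \ref{lem:deadcore}.
\end{proof}

We use two theorems of Caffarelli \cite{Caffarelli77,Caffarelli98} on these classical solutions. First, $v$ is convex. Second, given $\vartheta_0,\vep>0$ there is $\rho\in(0,1)$, depending only on $n$, $\vartheta_0$ and $\vep$, such that $\{v=0\}$ is $\vep$-flat in $B_\rho$ whenever $|\{v=0\}\cap B_1|\geq\vartheta_0|B_1|$.

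The measure of the contact set is upper semicontinuous under uniform convergence. So the second theorem and Lemma \ref{lem:limit} give, by contradiction, the following statement. Given $\vartheta_0,\vep>0$, there are $\rho\in(0,1)$ and $\sigma_0>0$ such that
\begin{equation}\label{eq:thickflat}
\sigma<\sigma_0,\quad v\in\mathcal G_s,\quad\vartheta(1)\geq\vartheta_0\qquad\Longrightarrow\qquad\Lambda~\hbox{is}~\vep\hbox{-flat in}~B_\rho.
\end{equation}
We cannot combine this directly with Theorem \ref{thm:flat}$(c)$, because the flatness required there depends on $s$. The next lemma closes this gap.

\subsection{Thick contact sets}

\begin{lem}\label{lem:thick}
For every $\vartheta_0\in(0,1/4)$ there is $\sigma_0>0$ such that, if $\sigma<\sigma_0$, every nondegenerate point with $\limsup_{r\to0}\vartheta(r)>\vartheta_0$ is regular.
\end{lem}

\begin{proof}
Apply \eqref{eq:thickflat} with $\vep$ so small that $\vep$-flatness implies density at least $1/4$. If $r$ is small and $\vartheta(r)\geq\vartheta_0$ then, by induction, $\vartheta(\rho^ir)\geq\vartheta_0$ for all $i$. So $\vartheta\geq\vartheta_1=\vartheta_0\rho^n$ at all smaller scales. Let $V$ be a blow-up. Its contact set has density at least $\vartheta_1$ in every ball $B_R$. By \eqref{eq:thickflat} again, it is $\vep(\sigma)$-flat in every $B_R$, where $\vep(\sigma)\to0$ as $\sigma\to0$, independently of $V$.

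We claim that, for small $\sigma$,
\begin{equation}\label{eq:oned}
\int_{B_1}\partial_eV=0\qquad\Longrightarrow\qquad\partial_eV\equiv0.
\end{equation}
If not, there are $\sigma_j\to0$, such blow-ups $V_j$, and nonzero derivatives $w_j=\partial_{e_j}V_j$ with $\int_{B_1}w_j=0$. By \eqref{eq:twosided}, $|w_j|\leq CR^{2s_j-1}$ in $B_R$ for $R\geq1$. Hence $R^{-3/2}\fint_{B_R}|w_j|$ attains its maximum over $R\geq1$ at some $R_j$. The functions $\tilde w_j=w_j(R_j\,\cdot)/\fint_{B_{R_j}}|w_j|$ satisfy
\begin{equation}\label{eq:growth}
\fint_{B_1}|\tilde w_j|=1,\qquad\fint_{B_R}|\tilde w_j|\leq R^{3/2}\quad\hbox{for}~R\geq1/R_j.
\end{equation}

Lemma \ref{lem:caccioppoli}, whose constant does not depend on $s$, applies to difference quotients of $V_j$ by \eqref{eq:difference}. So the $\tilde w_j$ are bounded in $H^1_{\loc}$, and a subsequence converges in $L^1_{\loc}$ to some $w\in H^1_{\loc}$. Now $w_j$ vanishes on the contact set of $V_j$, and $(-\Delta)^{s_j}w_j=0$ outside it. Use the flatness in the ball of radius $R_j\vep(\sigma_j)^{-1/2}$, and control the tails by \eqref{eq:growth}. After a rotation, we find that $w=0$ in $\{x_n<0\}$ and $\Delta w=0$ in $\{x_n>0\}$. By the growth bound, $w$ is a nonzero multiple of $(x_n)_+$, so $\fint_{B_R}|w|=R$.

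If $\limsup R_j>1$, this contradicts \eqref{eq:growth} for some $R<1$. If $R_j\to1$, it contradicts $\int_{B_1}w_j=0$. This proves \eqref{eq:oned}.

The directions $e$ in \eqref{eq:oned} fill at least a hyperplane, so $V$ depends on one variable only. A closed set that is invariant along a hyperplane and $\vep$-flat in every $B_R$, with $\vep$ small, is a half-space with $0$ on its boundary. By \eqref{eq:halfspace}, $V$ has the form $U_{c,e,0}$, and the point is regular.
\end{proof}

\subsection{Thin contact sets}

\begin{lem}\label{lem:thin}
There are $\vartheta_0\in(0,1/4)$ and $\sigma_0>0$ such that, if $\sigma<\sigma_0$, every nondegenerate point with $\limsup_{r\to0}\vartheta(r)\leq\vartheta_0$ is singular.
\end{lem}

\begin{proof}
Assume \eqref{eq:normalization}, and suppose that the point is not singular, that is, $H(0)=0$. Fix a smooth radially nonincreasing cutoff $\eta$, supported in $B_1$, with $\eta=1$ on $B_{1/2}$. For small $r$ let
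$$A(r)=-\int\eta(y/r)D^2\Phi(y)\,d\mu(y)=H_0(0)+\int\big(1-\eta(y/r)\big)D^2\Phi(y)\,d\mu_1(y).$$
The second equality is \eqref{eq:H}. It identifies $A(r)$ as the Hessian at $0$ of the far field. By Proposition \ref{prop:C11}, $A(r)\to0$ as $r\to0$.

\emph{Step 1.} Let $|A|$ denote the Hilbert--Schmidt norm. We claim that, if $\vartheta_0$ and $\sigma$ are small, then for all sufficiently small $r$ (depending on $v$),
\begin{equation}\label{eq:A}
\begin{gathered}
\tr A(r)>0,\qquad|A(r)|^2\leq2(\tr A(r))^2,\\
A(r)y\cdot y\leq\frac{\tr A(r)}{2n}|y|^2\quad\hbox{for}~y\in\Lambda,~r/2\leq|y|\leq r.
\end{gathered}
\end{equation}

Let $\psi$ be a radial mollifier and let $E=(1-\eta)D^2\Phi-\psi*D^2\Phi$. By \eqref{eq:hessian}, $\nabla\Phi=-c_0x|x|^{-\beta}$ with $c_0\leq C$. Hence $|E(y)|\leq C(1+|y|)^{-\beta-1}$, uniformly in $\sigma$. Put $\lambda_r=r^{-2}\fint_{B_r}v$, and choose $r_1$ so small that \eqref{eq:twosided} holds for $R\leq2r_1$. As $H_0$ is smooth, \eqref{eq:H} and a change of scale give
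\begin{equation}\label{eq:farfield}
\frac{A(r)}{\lambda_r}=\psi*D^2v_r(0)+\int_{B_{r_1/r}}E\,d\mu_r+\frac{O(r)}{\lambda_r},
\end{equation}
where $O(r)$ depends on $v$. The last term tends to $0$ with $r$, since $\lambda_r\geq c(v)r^{2\sigma}$. By \eqref{eq:twosided}, $\mu_r(B_R)\leq CR^n$ for $1\leq R\leq r_1/r$. As $\beta+1\geq n+1/2$, the part of the integral over $|y|>R$ is at most $CR^{-1/2}$.

If the claim is false, there are $\sigma_j\to0$, solutions $v_j$, and radii $r_j$ as small as we wish, at which $\vartheta(r_j)\to0$ and \eqref{eq:A} fails. We take $r_j$ so small that $(v_j)_{r_j}\in\mathcal G_{s_j}$ and the last term in \eqref{eq:farfield} is at most $1/j$.

Apply Lemma \ref{lem:limit}. The contact set of the limit has no interior points in $B_1$. It is convex and contains $0$, so it has measure zero. The limit is therefore $\frac12Mx\cdot x$, with $M\geq0$ and $\tr M=c>0$, and the rescaled measures tend to $0$. By \eqref{eq:farfield}, $A(r_j)/\lambda_{r_j}\to M$. Finally, $|M|\leq\tr M$, and every limit $y$ of rescaled contact points satisfies $My\cdot y=0$. So \eqref{eq:A} holds for large $j$, a contradiction.

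\emph{Step 2.} The measure $d\nu_r=c_0\,\partial_r[\eta(y/r)]\,|y|^{-\beta}d\mu$ is nonnegative and is carried by $\Lambda\cap\{r/2\leq|y|\leq r\}$. By \eqref{eq:hessian},
$$A'(r)=\int\Big(I-\beta\frac{y\otimes y}{|y|^2}\Big)\,d\nu_r.$$
Since $n-\beta=2\sigma$, it follows that
$$\frac{d}{dr}(\tr A)^2=4\sigma\,\tr A\;\nu_r(\R^n).$$
On the other hand, by \eqref{eq:A} and $\beta<n$,
$$\frac{d}{dr}|A|^2=2\int\Big(\tr A-\beta\frac{Ay\cdot y}{|y|^2}\Big)\,d\nu_r\geq\tr A\;\nu_r(\R^n).$$
Integrating from $r=0$, we get $|A|^2\geq(\tr A)^2/(4\sigma)$. For $\sigma<1/8$ this contradicts \eqref{eq:A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alternative}]
Take $\vartheta_0$ from Lemma \ref{lem:thin}. Choose $s_n\leq5/4$ such that Lemmas \ref{lem:thick} and \ref{lem:thin} both apply for $1<s<s_n$. Together with Corollary \ref{cor:strata}, they give $(a)$.

For $(b)$, note that $\beta\geq n-1$. By $(a)$, the nondegenerate points are covered by countably many Lipschitz hypersurfaces, so they are $\mu$-null by Corollary \ref{cor:strata}. At degenerate points the upper density of $\mu$ with respect to Lebesgue measure is finite, by \eqref{eq:degenerate}. Hence the restriction of $\mu$ to these points is absolutely continuous. In the interior of $\Lambda$, \eqref{eq:kernel} shows that $\mu=Pv+g$ is a smooth function. Outside $\Lambda$ it vanishes.
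\end{proof}

\end{document}
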